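# The long-range to short-range crossover at the Yang–Lee edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the ferromagnetic Ising model on $\mathbb Z$ with couplings of order $|x-y|^{-1-\alpha}$, where $\alpha\ge1$, at any temperature above the critical one. We prove that the limiting proportion of Lee–Yang zeros within distance $\varepsilon$ of the edge of their support is $\varepsilon^{1+\sigma+o(1)}$, where
$$\sigma=\max\Big\{\frac{1-\alpha}{1+\alpha},\,-\frac12\Big\}.$$
The edge exponent therefore crosses over continuously to its nearest-neighbour value at $\alpha=3$, as Sak's criterion predicts. On $\mathbb Z^2$ we prove that $\sigma=(2-\alpha)/(2+\alpha)$ for $1\le\alpha\le2$.

## 1 Introduction

Let $J:\mathbb Z^d\to[0,\infty)$ be summable, with $J(x)=J(-x)$ and $J(0)=0$. We absorb the temperature into $J$ and write $|\cdot|$ for the supremum norm. The **Ising model** on a finite set $\Lambda\subset\mathbb Z^d$, in the imaginary field $i\theta$, has partition function
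$$Z_\Lambda(\theta)=2^{-|\Lambda|}\sum_{\varphi\in\{\pm1\}^\Lambda}\exp\Big(\sum_{\{x,y\}\subset\Lambda}J(x-y)\varphi_x\varphi_y+i\sum_{x\in\Lambda}\theta_x\varphi_x\Big).$$
For a constant field, Lee and Yang [12] proved that all zeros of $Z_\Lambda$ are real. As $\Lambda$ runs through larger and larger boxes, their empirical distribution converges to a symmetric probability measure $\mu$ on $\mathbb R/\pi\mathbb Z$.

We assume throughout that the model is in its **high-temperature phase**, meaning that the zero-field susceptibility $\sum_x\langle\varphi_0\varphi_x\rangle$ is finite. This holds at every temperature above the critical one [1]. In particular it always holds when $d=1$ and $\sum_x|x|J(x)<\infty$ [16]. The support of $\mu$ then lies at a positive distance $\theta_c$ from the origin, and $\theta_c$ is called the **Yang–Lee edge**. For $0\le\theta<\theta_c$, the susceptibility in the field $i\theta$ is
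$$\chi(\theta)=\int\frac{\mu(du)}{\sin^2(u-\theta)}.$$

The location of the edge is well understood. Camia, Jiang and Newman [4] proved that the first zero is monotone in the couplings. For the nearest-neighbour model, Jiang and Newman [10], building on Ott [13], proved that it converges to $\theta_c$ and that $\theta_c>0$ throughout the high-temperature phase. Much less is known about the behaviour of $\mu$ near the edge.

**The edge exponent.** The edge is expected to be a critical point in its own right [6, 11], with an exponent $\sigma$ such that
$$\mu([\theta_c,\theta_c+\varepsilon])=\varepsilon^{1+\sigma+o(1)}\qquad\text{and}\qquad\chi(\theta_c-D)=D^{\sigma-1+o(1)}.$$
The nearest-neighbour chain has $\sigma=-1/2$ by explicit calculation, and Wang and Kim [21] gave a transfer-matrix argument that this value is shared by chains of finite range. For short-range models in two dimensions, Cardy [5] predicted $\sigma=-1/6$.

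Suppose now that $J(x)\asymp|x|^{-d-\alpha}$. Sak's criterion [17] predicts that the anomalous dimension $\eta$ equals $2-\alpha$ until it reaches its short-range value $\eta_{\rm SR}$. Combined with Fisher's relation $\sigma=(d-2+\eta)/(d+2-\eta)$ [6], it gives
$$\sigma=\max\Big\{\frac{d-\alpha}{d+\alpha},\ \sigma_{\rm SR}(d)\Big\}\qquad(\alpha>d/3).\tag{1.1}$$
The predicted crossover is at $\alpha=3$ when $d=1$ and at $\alpha=14/5$ when $d=2$. Both values exceed $2$, because $\eta_{\rm SR}$ is negative at the Yang–Lee edge. The criterion has been questioned in this situation: Theumann and Gusmão [20] argued from a perturbative calculation that the exponents should instead jump at $\alpha=2$. Glumac and Uzelac [7] studied the one-dimensional crossover numerically. We know of no published proof of the value of $\sigma$ for a model on $\mathbb Z^d$ with power-law couplings.

**Our results.** We prove (1.1) on both sides of the crossover in one dimension, and up to $\alpha=2$ in two dimensions.

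**Theorem 1.1.** *Suppose that the model is in its high-temperature phase and that one of the following holds.*

*(a) $J(x)\asymp|x|^{-d-\alpha}$ for $x\neq0$, where either $d=1$ and $1\le\alpha\le3$, or $d=2$ and $1\le\alpha\le2$. In this case put $\sigma=(d-\alpha)/(d+\alpha)$.*

*(b) $d=1$, $J(1)>0$ and $J(x)=O(|x|^{-4})$. In this case put $\sigma=-1/2$.*

*Then there is a constant $C$ such that, as $D\downarrow0$,*
$$D^{\sigma-1+o(1)}\le\chi(\theta_c-D)\le CD^{\sigma-1}.$$

**Corollary 1.2.** *Under the same hypotheses, $\varepsilon^{1+\sigma+o(1)}\le\mu([\theta_c,\theta_c+\varepsilon])\le C\varepsilon^{1+\sigma}$ as $\varepsilon\downarrow0$.*

For $d=1$ and $\alpha>1$ these results hold at every temperature. They show that nothing happens at $\alpha=2$, and that $\sigma$ reaches $-1/2$ exactly at $\alpha=3$. No small parameter or reflection positivity is needed. The assumption $\alpha\ge1$ is used only through $\alpha>d/3$.

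**About the proof.** There are two upper bounds on $\chi$. Short edges give $D^{-3/2}$, through a correlation inequality that survives in an imaginary field. Long edges give $D^{-2\alpha/(d+\alpha)}$. For the second bound we split a flat kernel off $J$, keep the remainder, and show that too large a susceptibility forces a bounded quantity to blow up. This splitting and this kind of runaway argument are due to Hutchcroft [8] in the setting of long-range percolation, and [9] uses the inconsistency of mean-field equations in low dimensions in a similar way. We follow the flat kernel along the characteristics of a complex Burgers equation, a device familiar from free convolution [3].

For the lower bound we truncate $J$ at range $r$. The subharmonicity method of Penrose and Lebowitz [14] shows that the correlation length of the truncated model grows at most like $D^{-1/2}$ as its edge is approached. On the other hand, edges longer than $r$ do little more than translate the picture as long as $D\gg r^{-(d+\alpha)/2}$. Alternating these two steps, we show that the correlation length is $O(r)$ at distance $r^{-a}$ from the edge, for $a$ arbitrarily close to $\min\{2,(d+\alpha)/2\}$. In one dimension, the competition between the two terms of this minimum is the crossover.

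## 2 Proof

A **kernel** is a symmetric function $K$ with $0\le K\le J$, and we attach the subscript $K$ to quantities in the model with couplings $K$. For $r\in\mathbb N\cup\{\infty\}$, the subscript $r$ refers to the kernel $J\mathbf 1_{|x|\le r}$, whose edge we denote by $\theta_r$. Constants $c,C$ may depend on $J$, but not on $K$, $r$ or $\Lambda$. We put
$$h=\frac{d+\alpha}{2},\qquad p=\frac\alpha h=\frac{2\alpha}{d+\alpha}.$$

### 2.1 Positivity and analyticity

Fix a kernel $K$ and a finite set $\Lambda$. Write $\partial_x=\partial/\partial\theta_x$ and
$$F=-\log\frac{Z_\Lambda(\theta)}{Z_\Lambda(0)},\qquad m_x=\partial_xF,\qquad G_{xy}=\partial_x\partial_yF,\qquad T_{xyz}=\partial_x\partial_y\partial_zF.$$
Thus $\langle\varphi_x\rangle=im_x$, the function $G$ is the truncated two-point function, and $G_{xx}=1+m_x^2$. A scalar argument always denotes a constant field. Let $\theta_\Lambda\le\pi/2$ be the first positive zero of $Z_\Lambda$. We use two known theorems.

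* **Lee–Yang** [12]. If $\operatorname{Im}\theta_x>0$ for all $x$, then $Z_\Lambda(\theta)\ne0$, and consequently $\operatorname{Im}m_x>0$ for all $x$.
* **Shlosman** [18] **and Camia–Jiang–Newman** [4, Theorem 1]. The zero-field Ursell functions $u_{2k}$, at points that need not be distinct, have the property that $(-1)^{k-1}u_{2k}$ is nonnegative and nondecreasing in each coupling.

The quantities in the second theorem are the derivatives of $F$ at the origin. Hence, at any $\theta\in[0,\theta_\Lambda)$, every derivative of $F$ is nonnegative and is nondecreasing in $\theta$, $K$ and $\Lambda$. We call this property **monotonicity**. It implies that $\theta_\Lambda$ is nonincreasing in $K$ and $\Lambda$. Put
$$\theta_c(K)=\inf_\Lambda\theta_\Lambda,\qquad\Sigma_K=\{u\in\mathbb R:\operatorname{dist}(u,\pi\mathbb Z)\ge\theta_c(K)\}.$$

The function $z\mapsto m_x(z)$ is $\pi$-periodic, maps the upper half-plane to itself, and tends to $i$ as $\operatorname{Im}z\to\infty$. It is therefore an average of the functions $\cot(u-z)$ over the zeros $u\in\Sigma_K$.

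Let $g\ge0$ and $\operatorname{Im}z>0$. The function $a\mapsto m_x(z+ag)$ has positive imaginary part on the disc $|a|<\operatorname{Im}z/\max g$. The Schwarz lemma gives
$$\Big|\sum_yg(y)G_{xy}(z)\Big|\le2(\max g)\,\frac{\operatorname{Im}m_x(z)}{\operatorname{Im}z}.\tag{2.1}$$
Taking $g=\mathbf 1_{\{y\}}$ and using the cotangent representation, we obtain
$$|G_{xy}(z)|\le C\operatorname{dist}(z,\Sigma_K)^{-2}\qquad(|\operatorname{Im}z|\le1).\tag{2.2}$$

In Proposition 2.1 we show, working only in finite volume, that $\theta_c(K)>0$. Monotonicity and Vitali's theorem then give translation-invariant limits $m(z)$ and $G(x,y;z)$ as $\Lambda\uparrow\mathbb Z^d$. They are holomorphic off $\Sigma_K$ and inherit (2.1) and (2.2). Moreover
$$m(z)=\int\cot(u-z)\,\mu(du),\qquad\chi(\theta)=m'(\theta)=\sum_yG(0,y;\theta).$$
The Taylor series of $m$ dominates that of every finite-volume $m_x$. So, as in [10], $\theta_c(K)$ is exactly the edge of the support of $\mu$.

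Extending $\mu$ periodically to $\mathbb R$, we have $m^{(k)}(\theta)=k!\int_{\mathbb R}(u-\theta)^{-k-1}\mu(du)$ for $k\ge1$. Hence, at $\theta=\theta_c(K)-D\ge0$,
$$1\le\chi\le CD^{-2},\qquad0\le m^{(k+j)}\le\frac{(k+j)!}{k!}D^{-j}m^{(k)}\quad(k\text{ odd},\ j\ge0).\tag{2.3}$$

Finally we record how the model depends on the couplings. The derivative of $Z_\Lambda$ in the coupling of $\{u,v\}$ is $-\partial_u\partial_vZ_\Lambda$. The derivative of $F$ is therefore $m_um_v-G_{uv}$, up to a constant. Let $K_s=K+sI$ be a family of kernels with $I\ge0$, and put $t=\sum_yI(y)$ and $\delta=\max I$. At $\theta\in[0,\theta_\Lambda)$,
$$\begin{aligned}\partial_sm_x&=\sum_{u,v}I(u-v)\big(G_{xu}m_v-\tfrac12T_{xuv}\big),\\0\le\partial_sG_{xy}&\le\sum_{u,v}I(u-v)\big(G_{xu}G_{vy}+T_{xyu}m_v\big).\end{aligned}\tag{2.4}$$
Integrate the first identity in $s$ and let $\Lambda\uparrow\mathbb Z^d$ by monotone convergence. This gives
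$$\partial_sm=t\,mm'-\tfrac12H',\qquad\text{where }H(z)=\sum_yI(y)G(0,y;z).\tag{2.5}$$
By analytic continuation, (2.5) holds off $\Sigma_{K_s}$. Its right side is continuous in $s$ by (2.4). At real points $0\le\theta<\theta_c(K_s)$, monotonicity gives
$$0\le H^{(k+1)}\le\delta\,m^{(k+2)}\qquad(k\ge0).\tag{2.6}$$

### 2.2 Consequences of the random current expansion

In this subsection we show that the susceptibility diverges at the edge, and we prove the short-range upper bound.

**Proposition 2.1.** *Every kernel satisfies $\theta_c(K)\ge c$ and $\chi_K(\theta_c(K)-D)\ge cD^{-1/3}$.*

**Proposition 2.2.** *If $d=1$ and $J(1)>0$, then $\chi_r(\theta_r-D)\le CD^{-3/2}$ for all $1\le r\le\infty$ and $0<D\le\theta_r$.*

We start from a standard expansion. In a real positive field, the switching lemma writes $Z_\Lambda^2G_{xz}$ as the weight of pairs of currents, with sources $\{x\}\triangle\{z\}$ and $\varnothing$, whose sum does not connect $x$ to the ghost vertex (see [1]). Conditioning on the cluster $\Gamma$ of $x$ gives
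$$\partial_xZ_\Lambda\,\partial_zZ_\Lambda-Z_\Lambda\,\partial_x\partial_zZ_\Lambda=\sum_{\Gamma\ni x,z}k_\Gamma(x,z)\,Z_{\Lambda\setminus\Gamma}^2.\tag{2.7}$$
Here $k_\Gamma(x,z)\ge0$ is the weight of pairs of currents inside $\Gamma$ that have these sources and whose sum connects $\Gamma$. It does not depend on the field, and $k_{\{x\}}(x,x)=1$. By analyticity, (2.7) holds for all complex fields.

For $\theta\in[0,\theta_\Lambda)$ put $R_\Gamma=Z_{\Lambda\setminus\Gamma}/Z_\Lambda>0$, so that $G_{xz}=\sum_\Gamma k_\Gamma(x,z)R_\Gamma^2$. The next lemma gives imaginary-field versions of the inequalities of Simon [19] and Griffiths.

**Lemma 2.3.** *For $\theta\in[0,\theta_\Lambda)$ and $x,y,z\in\Lambda$,*
$$\sum_{\Gamma\ni y}k_\Gamma(x,z)R_\Gamma^2\le\frac{G_{xy}G_{yz}}{G_{yy}}\le G_{xz}.$$

*Proof of Lemma 2.3.* Let $e_y$ be the unit field at $y$. For every set $A\ni y$,
$$Z_A(\theta+\psi e_y)=Z_A(\theta)(\cos\psi-m_y^A\sin\psi),$$
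where $m_y^A$ is computed in $A$. Choose $\psi\in(0,\pi)$ with $\cot\psi=m_y$, so that $\sin^{-2}\psi=G_{yy}$. At the field $\theta+\psi e_y$, the function $Z_\Lambda$ vanishes and $\partial_xZ_\Lambda$ equals $-Z_\Lambda(\theta)G_{xy}\sin\psi$. Evaluating (2.7) at this field gives
$$G_{xy}G_{yz}=G_{yy}\sum_{\Gamma\ni y}k_\Gamma(x,z)R_\Gamma^2+\sum_{\Gamma\not\ni y}k_\Gamma(x,z)R_\Gamma^2\big(m_y-m_y^{\Lambda\setminus\Gamma}\big)^2.$$
By monotonicity, the last square lies between $0$ and $m_y^2\le G_{yy}$. Both inequalities follow. ∎

*Proof of Proposition 2.1.* We adapt the argument of Aizenman and Newman [2]. Put $m^*=\max_xm_x$ and $\chi^*=\max_x\sum_yG_{xy}$, so that $\tan\theta\le m^*\le\theta\chi^*$.

To estimate $\partial_\theta\log R_\Gamma$, add the spins of $\Gamma$ to $\Lambda\setminus\Gamma$ as isolated spins, and then turn on the couplings that touch them. Each isolated spin contributes $\tan\theta$ to $\partial_\theta F$. Each coupling contributes at rate $\partial_\theta(m_um_v-G_{uv})$, which is at most $2m^*\chi^*$ by monotonicity. Hence $\partial_\theta\log R_\Gamma\le C|\Gamma|(\chi^*)^2$. By Lemma 2.3 and $G_{yy}\ge1$,
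$$\partial_\theta\sum_zG_{xz}\le C(\chi^*)^2\sum_{y,z}\sum_{\Gamma\ni y}k_\Gamma(x,z)R_\Gamma^2\le C(\chi^*)^4.$$
Thus $(\chi^*)^{-3}$ is Lipschitz, uniformly in $\Lambda$. It tends to zero at $\theta_\Lambda$, so $\chi^*(\theta)^{-3}\le C(\theta_\Lambda-\theta)$. At $\theta=0$ the high-temperature assumption gives $\theta_\Lambda\ge c$. Letting $\Lambda\uparrow\mathbb Z$ or $\mathbb Z^d$, as appropriate, gives the second claim. ∎

*Proof of Proposition 2.2.* Put $W=m_0m_1-G_{01}=-\langle\varphi_0\varphi_1\rangle$, and let $Z^-$ be the partition function with the edge $\{0,1\}$ removed. Then
$$Z^-/Z_\Lambda=\cosh J(1)+W\sinh J(1).$$
Monotonicity of $F$ gives $Z^-(\theta)/Z^-(0)\le Z_{\Lambda\setminus\{0\}}(\theta)/Z_{\Lambda\setminus\{0\}}(0)$, and hence $Z^-\le CZ_{\Lambda\setminus\{0\}}$. Also $R_{\{0\}}^2\le G_{00}$ by (2.7). Therefore $W\le CG_{00}^{1/2}$, and in infinite volume
$$G(0,0)-G(0,1)=1+W\le C(1+m^2)^{1/2}.$$
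The second inequality of Lemma 2.3 gives $G(0,n)\ge G(0,0)\rho^n$, where $\rho=G(0,1)/G(0,0)$. Summing over $n\ge0$,
$$m'\ge\frac{G(0,0)}{1-\rho}\ge c(1+m^2)^{3/2}.$$
So $m/\sqrt{1+m^2}$ has derivative at least $c$ and is bounded by $1$. This forces $m(\theta_r-D)\le CD^{-1/2}$. By convexity, $\chi_r(\theta_r-D)\le2m(\theta_r-D/2)/D\le CD^{-3/2}$. ∎

### 2.3 The upper bound from long edges

Throughout this subsection we assume that $J(x)\ge c_0|x|^{-d-\alpha}$ for $x\ne0$, and that $\alpha>d/3$. The second condition is equivalent to $p>1/2$.

**Proposition 2.4.** *There is a constant $C$ such that $\chi_r(\theta_r-D)\le CD^{-p}$ whenever $1\le r\le\infty$ and $Cr^{-h}<D\le\theta_r$.*

We deduce this from a lemma which says that a large susceptibility obeys a mean-field differential inequality.

**Lemma 2.5.** *For each $\varepsilon>0$ there is $M<\infty$ with the following property. If $\chi=\chi_r$ satisfies $MD^{-p}\le\chi\le r^\alpha$ at $\theta=\theta_r-D\ge0$, then at this point*
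$$\frac{\chi''}{\chi}\ge3\Big(\frac{\chi'}{\chi}\Big)^2-\frac{\varepsilon}{D^2}.$$

*Proof of Lemma 2.5.* Let $\gamma>0$ be small, and put $\eta=\gamma D$ and $z_0=\theta+i\eta$. Consider
$$U=\frac1{m'(z)},\qquad V=\frac{\operatorname{Im}z}{\operatorname{Im}m(z)},$$
with values $U_0,V_0$ at $z_0$. Taylor expansion using (2.3) gives $\chi U_0=1+O(\gamma)$, $\chi V_0=1+O(\gamma)$, and
$$\chi\,(\operatorname{Re}U_0-V_0)=\eta^2\Big(\frac{\chi''}{3\chi}-\frac{\chi'^2}{\chi^2}\Big)+O(\gamma^3).\tag{2.8}$$
It therefore suffices to prove that $\operatorname{Re}U_0-V_0\ge-C\gamma^3/\chi$ for large $M$, with $C$ independent of $\gamma$.

Let $\ell=\lceil(\gamma^3\chi)^{1/\alpha}\rceil\le r$, and split off the flat kernel
$$I(x)=c_0\ell^{-d-\alpha}\mathbf 1_{0<|x|\le\ell}.$$
For large $M$ we have $\gamma^3\chi\ge1$, and so $t\asymp\gamma^{-3}/\chi$. Moreover
$$\kappa:=\delta/\eta^2\le C_\gamma(\chi D^p)^{-2/p}\le C_\gamma M^{-2/p}.$$
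Choose $M$ so large that $\kappa\le\gamma^6$.

Let $m_s$, for $s\in[0,1]$, belong to the kernel $J\mathbf 1_{|x|\le r}-sI$. By (2.5), $\partial_sm=-t\,mm'+H'/2$. From (2.1) and the inequalities of Cauchy and Harnack,
$$|H^{(j)}(z)|\le C\delta\,\frac{\operatorname{Im}m(z)}{(\operatorname{Im}z)^{j+1}}\qquad(j=1,2).$$
Follow the characteristic $\dot z=t\,m_s(z)$ started from $z_0$. Its imaginary part increases, so it exists for all $s\in[0,1]$ and satisfies $\operatorname{Im}z\ge\eta$. Along it, $m$ has derivative $H'/2$ and $m'$ has derivative $-t\,m'^2+H''/2$. Hence
$$|\dot V-t|\le C\kappa V,\qquad|\dot U-t|\le C\kappa|U|^2/V.$$
The first inequality gives $V_s=(1+O(\kappa))(V_0+ts)$. As long as $|U_s|\le4(V_0+ts)$, the second then gives
$$|U_s-U_0-ts|\le C\kappa(V_0+ts).$$
Since $|U_0|\le2V_0$ and $\kappa$ is small, this holds up to $s=1$.

The Schwarz–Pick inequality for $m_1$ says that $|U_1|\ge V_1$. Since $V_0\le Ct$, we obtain
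$$V_0+t-C\kappa t\le|U_0+t|\le t+\operatorname{Re}U_0+\frac{|U_0|^2}{2t}.$$
Both $\kappa t$ and $|U_0|^2/t$ are $O(\gamma^3/\chi)$, which gives the required bound. ∎

*Proof of Proposition 2.4.* Use $\log(1/D)$ as time, and put
$$Q=D^p\chi,\qquad q=D\chi'/\chi.$$
By (2.3), $0\le q\le2$. The time derivative of $\log\chi$ is $q$, and that of $\log Q$ is $q-p$. Let $\omega=p-1/2>0$, and apply Lemma 2.5 with $\varepsilon=\omega/2$. Whenever $Q\ge M$ and $\chi\le r^\alpha$,
$$\dot q=D^2\frac{\chi''}{\chi}-q^2-q\ge2q^2-q-\frac\omega2.$$
The right side is at least $\omega/2$ when $q\ge p$.

Fix $Q_0\ge M$ that exceeds the value of $Q$ at $\theta=0$ for every $r$. Suppose that $Q$ first reaches $Q_0$ at $D=D_0$. Then $q\ge p$ at that time. From then on, as long as $\chi\le r^\alpha$, we have $Q\ge Q_0$ and $\dot q\ge\omega/2$.

During the next $4/\omega$ units of time, $\chi\le Q_0e^{8/\omega}D_0^{-p}$. If $D_0>Cr^{-h}$ with $C$ large, this is at most $r^\alpha$. In that case $q$ exceeds $2$ by the end of the interval, which is impossible. So $Q<Q_0$ for all $D>Cr^{-h}$. ∎

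### 2.4 Decay of correlations near the edge

From now on $d\le2$. Put $E_0=\theta_c(J)/20$. For $E\le E_0$ and $\xi\ge1$, we say that a kernel $K$ has **$(A,E,\xi)$-decay** if
$$G_K(0,y;\theta_c(K)-E)\le AE^{-2}e^{-|y|/\xi}\qquad\text{for all }y.$$
We use the two-constants theorem [15, Theorem 4.3.7] in the following form. If $f$ is holomorphic on a domain with $|f|\le1$, and $|f|\le e^{-n}$ on a part of the boundary having harmonic measure $w$ from a given point, then $|f|\le e^{-nw}$ at that point.

The first lemma, which is essentially due to Penrose and Lebowitz [14], will start our induction.

**Lemma 2.6.** *There is a constant $A$ such that $J\mathbf 1_{|x|\le r}$ has $(A,E_0,Ar)$-decay for every finite $r$.*

*Proof of Lemma 2.6.* In finite volume, $G_{0y}$ is a holomorphic function of the fugacity $e^{2iz}$ in the unit disc. Its Mayer series contains only connected diagrams joining $0$ to $y$, so it vanishes to order at least $|y|/r$ at the origin. It is bounded on $\operatorname{Im}z=1/2$ by (2.2). The Schwarz lemma then gives $|G_{0y}|\le Ce^{-|y|/r}$ on $\operatorname{Im}z=1$.

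Now apply the two-constants theorem in the rectangle
$$|\operatorname{Re}z-(\theta_r-E_0)|<E_0/2,\qquad|\operatorname{Im}z|<1,$$
on which $G_{0y}$ is bounded by (2.2). The harmonic measure of the top side, seen from the centre, depends only on $E_0$. ∎

The second lemma carries decay towards the edge and converts it into a lower bound on $\chi$.

**Lemma 2.7.** *Suppose that $K$ has $(A,E,\xi)$-decay. Let $0<D\le E$ and $\xi_D=\xi\sqrt{E/D}$. Then, with constants depending on $A$,*
$$G_K(0,y;\theta_c(K)-D)\le CD^{-2}e^{-c|y|/\xi_D},\tag{2.9}$$
$$\chi_K(\theta_c(K)-D)\ge cD^{-2}\big(\xi_D\log(\xi/D)\big)^{-d}.\tag{2.10}$$

*Proof of Lemma 2.7.* Substitute $z=\theta_c(K)-(\zeta+\sqrt D/2)^2$, where $\zeta$ lies in the half-disc $\{\operatorname{Re}\zeta>0,\ |\zeta|<3\sqrt E\}$. Then $\operatorname{dist}(z,\Sigma_K)\ge D/4$, so $|G(0,y;z)|\le CD^{-2}$ by (2.2).

On the segment $\zeta\in[\sqrt E,2\sqrt E]$ we have $0\le z\le\theta_c(K)-E$. There, monotonicity gives $G\le AD^{-2}e^{-|y|/\xi}$. By scaling and Hopf's lemma, this segment has harmonic measure at least $c\sqrt{D/E}$ in the slit half-disc, seen from $\zeta=\sqrt D/2$. The two-constants theorem gives (2.9).

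To prove (2.10), we first claim that $S_B=\sum_{x,y\in B}G_{xy}$ satisfies
$$\partial_\theta S_B\le2S_B^{1/2}\sum_{x\in B}\sum_yG_{xy}\tag{2.11}$$
for every finite set $B$. It suffices to prove this in finite volume. By the theorems of Lee–Yang and Hurwitz, the zeros $a_j$ of $a\mapsto Z_\Lambda(\theta+a\mathbf 1_B)$ are real, and $S_B=\sum_ja_j^{-2}$. The periodic meromorphic function
$$f(a)=\sum_ym_y(\theta+a\mathbf 1_B)$$
has nonnegative imaginary part in the upper half-plane, and its poles are among the $a_j$. So $f'(a)=\sum_jw_j(a_j-a)^{-2}$ with $w_j\ge0$. Hence
$$f''(0)\le\frac{2f'(0)}{\min_j|a_j|}\le2f'(0)S_B^{1/2},$$
which is (2.11).

Let $L=L(D)=\lceil C\xi_D\log(\xi/D)\rceil$. If $C$ is large, (2.9) gives $\sum_{|y|>L}G(0,y;\theta_c(K)-D/2)\le D$. By convexity in $\theta$, it follows that $\sum_{|y|>L}\partial_\theta G(0,y)\le2$ at $\theta_c(K)-D$.

Take $B=[-2L,2L]^d\cap\mathbb Z^d$. Then $\partial_\theta S_B\ge L^d\sum_{|y|\le L}\partial_\theta G(0,y)$ and $S_B\le|B|\chi$. Together with (2.11) and $\chi\ge1$, these give
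$$\chi'\le CL(D)^{d/2}\chi^{3/2}.$$
By Proposition 2.1, $\chi$ diverges at the edge. Integrating from the edge,
$$\chi(\theta_c(K)-D)^{-1/2}\le C\int_0^DL(u)^{d/2}\,du\le CD\,L(D)^{d/2}.\qquad∎$$

### 2.5 Adding long edges

We next show that a weak, widely spread addition to the kernel acts approximately as a translation of the field. For $1\le R\le\infty$ put
$$\|G_K(\theta)\|_R=\sum_yG_K(0,y;\theta)e^{|y|/R}.$$

**Lemma 2.8.** *Let $K$ and $K+I$ be kernels, where $I\ge0$ is supported on $|y|\le R$, has total mass $t$, and has maximum $\delta$. Let $0<D\le\theta_c(K)/4$ and $\theta_0=\theta_c(K)-D$. Suppose that*
$$t\|G_K(\theta_0)\|_R\le\tfrac18\qquad\text{and}\qquad\delta\le D^2/4.$$
*Then there is a point $\theta_*\in[0,\theta_c(K+I)-D/2]$ such that*
$$\|G_{K+I}(\theta_*)\|_R\le2\|G_K(\theta_0)\|_R,\tag{2.12}$$
$$m_{K+I}^{(k)}(\theta_*)\ge e^{-2(k+2)^2\delta/D^2}\,m_K^{(k)}(\theta_0-D)\qquad\text{for every odd }k.\tag{2.13}$$

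*Proof of Lemma 2.8.* Put $K_s=K+sI$, $\bar m=m_K(\theta_0)$, $\bar\chi=\chi_K(\theta_0)$ and
$$b(s)=\theta_0-st\bar m.$$
Since $\bar m\le\theta_0\bar\chi$ and $t\bar\chi\le1/8$, we have $b(s)\ge D$ for $s\in[0,1]$.

*Step 1: the edge stays to the right of $b(s)$.* Fix a finite $\Lambda$, and follow the model with kernel $K_s$ and field $b(s)$ as long as $b(s)$ lies below its first zero. By (2.4), the total derivative of $m_x$ is at most
$$t\big(\max_vm_v-\bar m\big)\sum_uG_{xu}.$$
Gronwall's lemma shows that $\max_vm_v\le\bar m$ throughout. Thus $F\le|\Lambda|\bar m\theta_0$ on $[0,b(s)]$, and no zero can reach $b(s)$. Since $\Lambda$ was arbitrary, $\theta_c(K_s)\ge b(s)$ for all $s\in[0,1]$.

Along the same line, the decrease of the field compensates the term $T_{xyu}m_v$ in (2.4). The total derivative of $G_{xy}$ is therefore at most $\sum_{u,v}G_{xu}I(u-v)G_{vy}$. So $g=\max_x\sum_yG_{xy}e^{|x-y|/R}$ satisfies $\dot g\le e\,t\,g^2$, and it remains below $2\|G_K(\theta_0)\|_R$. The same argument applies without the exponential weight. Hence, for $0\le\theta<b(s)$,
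$$m_{K_s}(\theta)\le\bar m,\qquad\chi_{K_s}(\theta)\le2\bar\chi,\qquad\|G_{K_s}(\theta)\|_R\le2\|G_K(\theta_0)\|_R.\tag{2.14}$$

*Step 2: a characteristic stays close to $b(s)$.* Let $\theta(s)$ solve $\dot\theta=-t\,m_{K_s}(\theta)$ with $\theta(0)=\theta_0-D$, and follow it as long as $b(s)-\theta(s)\ge D/2$. By (2.14), $\theta(s)\ge b(s)-D\ge0$.

By (2.5), (2.6), (2.3) and (2.14), the function $m$ decreases along this curve at rate at most
$$\delta\chi'/2\le4\delta\bar\chi/D\le D\bar\chi.$$
Its initial value is at least $\bar m-D\bar\chi$, so it stays above $\bar m-2D\bar\chi$. Consequently
$$b(s)-\theta(s)\ge D-2tD\bar\chi\ge3D/4,$$
and the curve continues to $s=1$. Put $\theta_*=\theta(1)$. Then $\theta_*\le\theta_c(K+I)-D/2$, and (2.12) follows from (2.14).

*Step 3: derivatives along the characteristic.* Differentiate (2.5) $k$ times. The motion of the curve cancels the term $t\,m\,m^{(k+1)}$, and the other terms of $t(mm')^{(k)}$ are nonnegative. By (2.6) and (2.3), for odd $k$,
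$$\frac d{ds}m^{(k)}\ge-\frac\delta2m^{(k+2)}\ge-\frac{2(k+2)^2\delta}{D^2}m^{(k)}.$$
Integrating gives (2.13). ∎

### 2.6 Proof of the main theorem

The following proposition turns the upper bounds for the truncated models into a lower bound for the full model.

**Proposition 2.9.** *Let $d\le2$ and $J(x)\le C|x|^{-d-\alpha}$. Suppose that*
$$\chi_r(\theta_r-D)\le CD^{-p}\qquad\text{whenever }Cr^{-h}<D\le\theta_r.\tag{2.15}$$
*Then $\chi(\theta_c-D)\ge D^{-2+d/a_*+o(1)}$ as $D\downarrow0$, where $a_*=\min\{2,h\}$.*

Call $a\in[0,a_*)$ **admissible** if there is a constant $A$ such that, for every large $r$, the kernel $J\mathbf 1_{|x|\le r}$ has $(A,E,Ar)$-decay for some $E\in[r^{-a}/A,\,Ar^{-a}]$. By Lemma 2.6, $0$ is admissible.

**Lemma 2.10.** *Under the hypotheses of Proposition 2.9, if $a$ is admissible then so is every $a'$ with*
$$a<a'<\frac{2h}{2+h-a}=a+\frac{(2-a)(h-a)}{2+h-a}.$$

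*Proof of Lemma 2.10.* Put $\lambda=2/(2+h-a)<1$. The upper bound on $a'$ is equivalent to each of the two inequalities
$$a'<\lambda h,\qquad\lambda(1-a/2)+a'/2<1.\tag{2.16}$$
It also implies $a'<a_*$. Let $R$ be large, and set
$$r=\lfloor R^\lambda\rfloor,\qquad D=R^{-a'},\qquad K=J\mathbf 1_{|x|\le r},\qquad I=J\mathbf 1_{r<|x|\le R}.$$
Since $a'>\lambda a$, Lemma 2.7 applies to $K$ at distance $D$.

We first check the hypotheses of Lemma 2.8. By the second inequality in (2.16), $\xi_D\le R^{1-\nu}$ for some $\nu>0$. So (2.9) makes the contribution of $|y|>R$ to $\|G_r(\theta_r-D)\|_R$ tend to zero, and
$$\|G_r(\theta_r-D)\|_R\le4\chi_r(\theta_r-D).$$
We also have $t\le Cr^{-\alpha}$ and $\delta\le Cr^{-2h}$. By the first inequality in (2.16) and by (2.15), there is $\nu'>0$ with
$$t\,\chi_r(\theta_r-D)\le CR^{-\alpha(\lambda-a'/h)}\to0,\qquad\delta\le D^{2+\nu'}.$$
Lemma 2.8 therefore gives a point $\theta_*$ at which
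$$G_R(0,y;\theta_*)\le CD^{-2}e^{-|y|/R}.\tag{2.17}$$

It remains to show that $\theta_*$ is within $O(D)$ of the new edge $\theta_R$. Let $N=\mu_r([\theta_r,\theta_r+D])$. For $D'\le D$, splitting the integral that defines $\chi_r$ gives
$$\chi_r(\theta_r-D')\le CND'^{-2}+CD^{-2}.$$
On the other hand, (2.10) and $d\le2$ give
$$\chi_r(\theta_r-D')\ge cD'^{-1}\big(r\log(r/D')\big)^{-2}.$$
Since $r\le D^{-1/a'}$, we may take $D'=D^n$ with $n$ a large constant and conclude that $N\ge D^{2n}$.

Let $k$ be an odd integer within $2$ of $\log(1/D)$. The exponential factor in (2.13) is then at least $1/2$. Using (2.13) and (2.3),
$$\tfrac12\,k!\,D^{2n}(3D)^{-k-1}\le\tfrac12m_r^{(k)}(\theta_r-2D)\le m_R^{(k)}(\theta_*)\le Ck!\,(\theta_R-\theta_*)^{-k-1}.$$
Taking $(k+1)$-th roots gives $\theta_R-\theta_*\le CD$. We also know that $\theta_R-\theta_*\ge D/2$. With $E=\theta_R-\theta_*$, the bound (2.17) shows that $a'$ is admissible. ∎

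*Proof of Proposition 2.9.* The increment in Lemma 2.10 is continuous and positive on $[0,a_*)$. So there are admissible values $a>0$ arbitrarily close to $a_*$. Fix one of them.

For small $D$ put $r=\lfloor cD^{-1/a}\rfloor$, with $c$ so small that $2D\le r^{-a}/A$. By (2.10),
$$\chi_r(\theta_r-2D)\ge cD^{-2+d/a}\big(\log(1/D)\big)^{-d}.$$
Apply Lemma 2.8 with $K=J\mathbf 1_{|x|\le r}$, $I=J\mathbf 1_{|x|>r}$ and $R=\infty$. Its hypotheses hold for small $D$, because $a<h$ gives
$$t\,\chi_r(\theta_r-D)\le CD^{\alpha/a-\alpha/h}\to0,\qquad\delta\le CD^{2h/a}=o(D^2).$$
Monotonicity and (2.13) with $k=1$ now give
$$\chi(\theta_c-D/2)\ge\chi(\theta_*)\ge\tfrac12\chi_r(\theta_r-2D).$$
Letting $a$ tend to $a_*$ completes the proof. ∎

*Proof of Theorem 1.1.* In case (a) we have $\alpha>d/3$ and $h\le2$. Proposition 2.4 gives (2.15) and, with $r=\infty$, the upper bound $\chi(\theta_c-D)\le CD^{-p}$. Proposition 2.9 gives the matching lower bound, since $2-d/h=p=1-\sigma$.

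In case (b) take $\alpha=3$, so that $h=2$ and $p=3/2=1-\sigma$. Proposition 2.2 gives both (2.15) and the upper bound. Proposition 2.9, which uses no lower bound on $J$, gives the lower bound. ∎

## 3 The corollary for the zeros

*Proof of Corollary 1.2.* Put $N(\varepsilon)=\mu([\theta_c,\theta_c+\varepsilon])$, and recall that $p=1-\sigma\in(0,2)$. The upper bound follows from
$$N(\varepsilon)\le4\varepsilon^2\chi(\theta_c-\varepsilon)\le C\varepsilon^{2-p}.$$
For the lower bound, let $D\le\varepsilon$. Split the integral defining $\chi$ into dyadic ranges of distance from the edge, and use the upper bound just proved on the ranges beyond $\varepsilon$. This gives
$$\chi(\theta_c-D)\le CN(\varepsilon)D^{-2}+C\sum_{j\ge0}(2^j\varepsilon)^{-p}\le CN(\varepsilon)D^{-2}+C\varepsilon^{-p}.$$
Take $D=\varepsilon^{1+\nu}$ with $\nu>0$ fixed. By Theorem 1.1 the left side is $D^{-p+o(1)}$, which is much larger than $\varepsilon^{-p}$. Hence $N(\varepsilon)\ge\varepsilon^{(1+\nu)(2-p)+o(1)}$, and we let $\nu\downarrow0$. ∎

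## 4 Open problems

**Two dimensions.** When $d=2$ and $J(x)\asymp|x|^{-2-\alpha}$ with $\alpha>2$, Propositions 2.4 and 2.9 show only that $(2-\alpha)/(2+\alpha)\le\sigma\le0$, provided that $\sigma$ exists. The obstacle is the exponent $1/2$ in the growth of $\xi_D$ in Lemma 2.7. It is sharp for chains, but the predicted value in the plane is $5/12$.

**Problem 4.1.** Prove (1.1) for $d=2$ and $2<\alpha\le14/5$.

**Finer asymptotics.** Our lower bounds lose a subpolynomial factor, and we have not shown that $\mu$ has a density near the edge.

**Problem 4.2.** Obtain lower bounds up to constants when $d=1$ and $\alpha\neq3$. Is there a logarithmic correction at $\alpha=3$?
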